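\documentclass{article}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\KK}{\mathcal K}
\newcommand{\CC}{\mathcal C}
\newcommand{\dd}{\mathrm d}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}

\title{Infinitely many virtual deformation classes of\\ Borel Anosov surface groups in $\mathrm{SL}_d\mathbb R$}
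\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use Chern--Simons forms to attach a Pontryagin number $P$ to a Borel Anosov representation of a closed surface group of genus $g$ into $\SL_d\R$. It is invariant under deformation and multiplicative under finite covers. For the representations of Hitchin, Barbot and Yao--Zhang, $P/(g-1)$ is a positive integer bounded in terms of $d$.

We show that $P$ satisfies no Milnor--Wood inequality as soon as $d$ has an odd divisor at least $17$. In every large genus it takes at least $cg^2$ values, and $P/(g-1)$ takes every rational value. Hence, in a fixed dimension, Borel Anosov surface groups form infinitely many classes up to deformation and finite covers. We also show that $P$ obstructs extension to hyperbolic $3$-manifold groups.
\end{abstract}

\tableofcontents

\section{Introduction}

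Let $\Sigma$ be a closed oriented surface of genus $g\geqslant2$. Hitchin~\cite{Hit} found components of the space of representations $\pi_1(\Sigma)\to\SL_d\R$ that generalize Teichm\"uller space. Labourie~\cite{Lab} proved that their elements satisfy the following condition, which we state in the form due to Kassel--Potrie~\cite{KP}. Write $\lambda_1,\dots,\lambda_d$ for the eigenvalues of a matrix, ordered by non-increasing modulus, and $\ell(\gamma)$ for the length of the closed geodesic of $\gamma$ in a negatively curved metric.

\begin{definition}\label{def:anosov}
A representation $\rho\colon\pi_1(\Sigma)\to\SL_d\R$ is \emph{Borel Anosov} if there are $c,C>0$ such that
\[
\log|\lambda_k(\rho(\gamma))|-\log|\lambda_{k+1}(\rho(\gamma))|\geqslant c\,\ell(\gamma)-C
\qquad\text{for all $\gamma$ and all $1\leqslant k<d$.}
\]
\end{definition}

These representations form an open set, and the basic problem is to describe its components. Few examples are known. Let $j\colon\pi_1(\Sigma)\to\SL_2\R$ be Fuchsian. Hitchin representations are the deformations of $\Sym^{d-1}j$. For odd $d$ there are also sums of two symmetric powers of $j$, beginning with Barbot's $j\oplus\mathbf 1$~\cite{Bar}. The first non-Hitchin examples in even dimension were found recently by Yao--Zhang~\cite{YZ}. They have the form $\rho_t\otimes\Sym^{k-1}j$, where $\rho_t$ is a small deformation of $j\oplus\mathbf1$ in the Bronstein--Davalo slice~\cite{BD}. The known topological results include the following.
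\begin{enumerate}
\item Guichard--Wienhard~\cite{GW10} introduced invariants which, in our setting, are the isomorphism classes of $d$ real line bundles over $T^1\Sigma$. Stecker--Treib~\cite{ST} showed that for odd $d$ there are at least $2^{2g-1}(d-1)+1$ components.
\item Kassel--Nolte~\cite{KN} constrained the homotopy class of the limit curve. They deduced that if $d=3$, or $d$ is even, or $g$ is odd, then all non-Hitchin Borel Anosov representations lie in one component of the $\mathrm{PSL}_d\R$-character variety.
\item The case $d=3$ was obtained independently by Faraco--Rungi~\cite{FR} and Brum--Carvajales--Potrie~\cite{BCP}. The latter show that several further invariants of a non-Hitchin representation agree with those of Barbot's examples.
\end{enumerate}

Each example above comes from one of the finitely many conjugacy classes of homomorphisms $\SL_2\R\to\SL_d\R$, and the invariants above are torsion. One might therefore hope for a finite classification in each dimension, at least up to finite covers. Call two Borel Anosov representations \emph{virtually deformation equivalent} if their pullbacks to some common finite cover of the two surfaces are joined by a path of Borel Anosov representations. We show that no finite classification exists.

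In Section~\ref{sec:P} we define the \emph{Pontryagin number} $P(\rho)\in\R$. The ratio $P(\rho)/(g-1)$ depends only on the virtual deformation class. It equals $(d^3-d)/6$ for Hitchin representations, $1$ for $j\oplus\mathbf 1$, and $(k^3+k)/2$ for the examples of Yao--Zhang. The Euler and Toledo numbers are bounded linearly in $g$ by Milnor--Wood inequalities. The Pontryagin number is not.

\begin{theorem}\label{thm:main}
Let $d=k(2n+1)$ with $n\geqslant8$ and $k\geqslant1$, and put $I=kn+(2n+1)(k^3-k)/6$. There are $g_0,c>0$ with the following property. For every $g\geqslant g_0$ and every integer $m$ with $|m|\leqslant cg^2$, there is a Borel Anosov representation $\rho_m$ of the genus $g$ surface group into $\SL_d\R$ with
\[
P(\rho_m)=I\,(g-1)+16km.
\]
For fixed $g$, the $\rho_m$ have the same Guichard--Wienhard invariants and freely homotopic limit curves.
\end{theorem}

We give three applications.

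\paragraph{Virtual deformation classes}

\begin{corollary}\label{cor:virtual}
If $d$ has an odd divisor at least $17$, then $P/(g-1)$ takes every rational value on Borel Anosov surface groups in $\SL_d\R$. There are therefore infinitely many virtual deformation classes. Infinitely many of them contain no Hitchin representation, no representation factoring through $\SL_2\R$, and none of the examples of Yao--Zhang.
\end{corollary}

\paragraph{Components in a fixed genus}

\begin{corollary}\label{cor:components}
For such $d$ and for $g\geqslant g_0$, at least $cg^2$ components of the space of Borel Anosov representations have the same Guichard--Wienhard invariants and lie in different orbits of the mapping class group.
\end{corollary}

\paragraph{Hyperbolic $3$-manifolds}
Sambarino's question (see \cite{CT}) asks in particular whether a closed hyperbolic $3$-manifold group can be Borel Anosov in $\SL_d\R$.

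\begin{proposition}\label{prop:3mfd}
A Borel Anosov representation of a closed hyperbolic $3$-manifold group into $\SL_d\R$ has $P=0$ on every quasi-Fuchsian surface subgroup.
\end{proposition}

So no virtual deformation of the earlier examples can occur as such a restriction. On the other hand, Corollary~\ref{cor:virtual} provides Borel Anosov surface groups with $P=0$.

\paragraph{The construction}
We deform $j^{\oplus n}\oplus\mathbf 1$, whose top eigenvalue has multiplicity $n$. A matrix version of the second variation computed in \cite{YZ} separates these $n$ eigenvalues; see \cite{BDL} for related domination results. The separation selects an attracting and a repelling flag in $\R^n$. We let these flags vary slowly over the surface, and we switch the deformation off on some large hyperbolic discs.

A geodesic crossing such a disc carries the attracting flag at its entry point to its exit point. So all we need is that every attracting flag on the boundary circle be transverse to every repelling flag on it. We take the two loops of flags to be Hopf circles in a transverse $3$-sphere of Evans--Riestenberg~\cite{ER}. Running through them $b$ and $b'$ times costs area of order $|b|+|b'|$, and changes $P$ by a multiple of the linking number $bb'$.

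\begin{remark}
We have not optimized the number $17$. The method says nothing about Barbot's question \cite{Bar} on the components in $\SL_3\R$. It also leaves open whether the number of components is finite in a fixed genus.
\end{remark}

\subsection*{Declaration of AI use}
This manuscript was produced by an AI system, starting from \cite{YZ}.

\section{The Pontryagin number}\label{sec:P}

\subsection{Flag fields and Chern--Simons forms}

Give $\Sigma$ a metric of curvature $\kappa<0$, and let $\pi\colon U\to\Sigma$ be the unit tangent bundle. Let $\omega$ be the connection form, with integral $2\pi$ on the fibres, and orient $U$ by $\omega\wedge\pi^*\vol$. Since $\dd\omega=-\kappa\,\pi^*\vol$,
\begin{equation}\label{eq:GB}
\int_U\omega\wedge\dd\omega=8\pi^2(g-1).
\end{equation}
For two connections $A,B$ on a real vector bundle, put $a=A-B$ and
\[
\cs(A,B)=2\int_0^1\tr(a\wedge F_{B+sa})\,\dd s .
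\]
Then $\dd\cs(A,B)=\tr F_A^2-\tr F_B^2$, and $\cs(A,B)+\cs(B,C)-\cs(A,C)$ is exact; see \cite{CS}. If $B$ is flat, then $\cs(A,B)=\tr(a\wedge\dd_Ba+\frac23a\wedge a\wedge a)$.

Let $E\to\Sigma$ be a Euclidean vector bundle with any connection $A$, and let $\Fl(E)$ be its bundle of full flags. The pullback of $E$ to $\Fl(E)$ is an orthogonal sum of lines. Let $B$ be the flat connection for which the unit vectors of these lines are parallel. The form $\cs(A,B)$ on $\Fl(E)$ is closed, because $\tr F_A^2$ comes from a surface.

Its class does not depend on $A$, since $\cs(A,A')$ is a $3$-form on $\Sigma$. It does not depend on the Euclidean structure either: a path of such structures gives a closed form on $\Fl(E)\times[0,1]$ in the same way. A \emph{flag field} is a continuous map $F\colon U\to\Fl(E)$ over $\Sigma$. We set
\[
P(F)=-\frac1{4\pi^2}\big\langle[\cs(A,B)],F_*[U]\big\rangle .
\]
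This number is invariant under homotopies of $F$ and under isomorphisms of bundles over $\Sigma$.

An ordered splitting $\mathcal L$ of $\pi^*E$ into lines defines a flag field, and we write $P(\mathcal L)$ for its number. By polar decomposition and smoothing, we may compute it from a smooth orthogonal splitting. It therefore does not depend on the order of the lines. For splittings of ranks $e$ and $e'$,
\begin{equation}\label{eq:sumtensor}
P(\mathcal L\oplus\mathcal L')=P(\mathcal L)+P(\mathcal L'),\qquad
P(\mathcal L\otimes\mathcal L')=e'P(\mathcal L)+eP(\mathcal L').
\end{equation}
For the second formula, use metric connections. The mixed terms in $\cs$ are then products of traces of skew matrices, so they vanish.

Now let $E$ be the flat bundle of a representation $\rho$. Then $\rho$ is Borel Anosov if and only if parallel transport along the geodesic flow has a dominated splitting $\pi^*E=L_1\oplus\dots\oplus L_d$ into lines \cite{Lab,BPS,KP}. We list the most expanded line first. The associated flag at $v\in U$ is the value of the limit map at the backward endpoint of $v$, and the limit map depends continuously on $\rho$ \cite[Theorem 5.13]{GW12}.

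\begin{definition}
The \emph{Pontryagin number} of $\rho$ is $P(\rho)=P(L_1\oplus\dots\oplus L_d)$.
\end{definition}

The description by the limit map shows that $P(\rho)$ is independent of the metric on $\Sigma$ and locally constant in $\rho$. By naturality it is invariant under mapping classes, and a finite cover multiplies it by the degree. Hence $P/(g-1)$ is constant on virtual deformation classes.

If a tensor product of two Borel Anosov representations is Borel Anosov, then its splitting is the tensor product splitting, up to order. Indeed, a continuous invariant line bundle agrees with some $L_i$ on each periodic orbit. These orbits are dense and $U$ is connected, so it agrees with one $L_i$ everywhere. Thus \eqref{eq:sumtensor} applies to such products.

\subsection{The Fuchsian model}\label{sec:model}

Consider a Riemann surface with a conformal metric and a square root $\KK^{1/2}$ of its canonical bundle. Let $\Sp$ be $\KK^{1/2}$ viewed as a real Euclidean plane bundle, with Levi-Civita connection $\nabla$. In a unitary frame, tangent vectors $v$ and spinors $s$ are complex numbers, and
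\[
\mathsf c(v)s=\overline{vs}
\]
is independent of the frame. The endomorphism $\mathsf c(v)$ is symmetric, with eigenvalues $\pm|v|$, and
\begin{equation}\label{eq:cliff}
[\mathsf c(1),\mathsf c(i)]=2i,\qquad[\mathsf c(v),i]=2\mathsf c(iv).
\end{equation}
The connection $\nabla^0=\nabla-\frac12\mathsf c$ has curvature $\frac i2(\kappa+1)\vol$. For a complete hyperbolic metric it is flat, with Fuchsian holonomy. For any metric, the eigenlines $\Sp_\pm$ of $\mathsf c(v)$ are parallel along unit speed geodesics, and transport for time $s$ multiplies them by $e^{\pm s/2}$.

Let $\Sigma$ be hyperbolic with holonomy $j$. Split $\Sym^{k-1}\Sp$ into weight lines over $U$, and let $A$ be induced by $\nabla$. Then $A-B=\omega J$, where $J$ is constant with eigenvalues $i\frac{k-1}2,i\frac{k-3}2,\dots,-i\frac{k-1}2$. So $\cs(A,B)=\tr(J^2)\,\omega\wedge\dd\omega$, and \eqref{eq:GB} gives
\begin{equation}\label{eq:sym}
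P(\Sym^{k-1}j)=\frac{k^3-k}6\,(g-1).
\end{equation}
Together with \eqref{eq:sumtensor}, this gives the values listed in the introduction. It also shows that $P/(g-1)$ is a positive integer for every Borel Anosov representation factoring through $\SL_2\R$.

\section{Variations of the eigenvalues on a cusped surface}

From now on $V=(\Sp\otimes\R^n)\oplus\R$. We extend $\nabla^0$ to $V$ using the trivial connections on $\R^n$ and $\R$, and write $\dd^0$ for the induced exterior derivative. The group $\mathrm{GL}_n\R$ acts on $V$ through $\R^n$ and preserves $\nabla^0$. An endomorphism of $V$ is \emph{even} if it is block diagonal, and \emph{odd} if it is block off-diagonal. Over the unit tangent bundle, $V=V_+\oplus V_0\oplus V_-$ with $V_\pm=\Sp_\pm\otimes\R^n$ and $V_0=\R$. We put $V_\perp=V_0\oplus V_-$ and use these subscripts for blocks.

\subsection{The reduced cocycle}\label{sec:reduced}

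Let the surface be complete, and let $D=\nabla^0+\eta$ with $\eta$ continuous and $\sup|\eta|\leqslant\varepsilon_*$, a small absolute constant. By the graph transform, $D$-transport along geodesics has a dominated splitting $W_+\oplus W_0\oplus W_-$ that is $O(\sup|\eta|)$-close to $V_+\oplus V_0\oplus V_-$. Its exponential rates are within $\frac1{20}$ of $\frac12,0,-\frac12$.

The bundle $W_+$ is the graph of a map $\Xi\colon V_+\to V_\perp$. Along each geodesic, $\Xi$ is the unique solution with $|\Xi|\leqslant1$ of
\begin{equation}\label{eq:riccati}
\dot\Xi=\tfrac12(\mathsf c-1)\Xi-\eta_{\perp+}-\eta_{\perp\perp}\Xi+\Xi\eta_{++}+\Xi\eta_{+\perp}\Xi .
\end{equation}
Here forms are evaluated on the velocity, and $\mathsf c$ acts by $0$ on $V_0$. The first term contracts at rate at least $\frac12$. So $\Xi$ depends continuously on the restriction of $\eta$ to the backward ray, in the compact-open topology.

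Identify $W_+$ with $V_+$ by projection. Transport along a geodesic segment $\sigma$ of length $s$ then has the form $e^{s/2}N(\sigma)$, where $N(\sigma)\in\mathrm{GL}_n\R$ is obtained by solving
\begin{equation}\label{eq:N}
\dot N=-(\eta_{++}+\eta_{+\perp}\Xi)N .
\end{equation}
We call $N$ the \emph{reduced cocycle}. Note that $N(\sigma)=1$ whenever $\eta$ vanishes along $\sigma$.

Suppose that $\eta=t\eta_1+t^2\eta_2+O(t^3)$ uniformly, with $\eta_1,\eta_2$ bounded and $\eta_1$ odd. Then \eqref{eq:riccati} and \eqref{eq:N} give $\dot N=(t^2Q+O(t^3))N$, where
\begin{equation}\label{eq:Q}
Q=-(\eta_2)_{++}-(\eta_1)_{+0}\,\Xi_1
\end{equation}
and $\Xi_1\colon V_+\to V_0$ is the bounded solution of $\dot\Xi_1=-\frac12\Xi_1-(\eta_1)_{0+}$.

\subsection{Cones}

For $1\leqslant k<n$, write $\xi=(\xi',\xi'')\in\R^k\oplus\R^{n-k}$ and put $\CC_k(m)=\{|\xi''|\leqslant m|\xi'|\}$. Fix $0<r<R$. A matrix $N$ is \emph{$\delta$-good} if
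\[
N\CC_k(m)\subset\CC_k((1-\delta)m)\ \text{ for all $k$ and all $m\in[r,R]$},\qquad |N\xi|\geqslant(1+\delta)|\xi|\ \text{ for all }\xi .
\]

We use the following \emph{cone criterion} \cite[Theorems A and B]{BG}. Suppose that every matrix in a compact subset of $\mathrm{GL}_n\R$ maps $\CC_k(r)$ into $\CC_k((1-\delta)r)$. Then, for products of these matrices, the ratio of the $k$-th to the $(k+1)$-st singular value grows uniformly exponentially. A continuous cocycle over a compact base with such growth has a dominated splitting with a $k$-dimensional dominating bundle. After a backward infinite product of these matrices, the dominating $k$-plane lies in $\CC_k(r)$, since it is a limit of images of planes in that cone.

\begin{lemma}\label{lem:cones}
Let $\mathcal A$ be a compact set of $n\times n$ matrices with positive definite symmetric part. There are a positive diagonal matrix $\Lambda$, a neighbourhood $\mathcal N$ of $\Lambda\mathcal A\Lambda$, and $c,s_0>0$ such that $1+sA$ is $cs$-good for all $A\in\mathcal N$ and $0<s\leqslant s_0$.
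\end{lemma}

\begin{proof}
Choose $c_0,C_0>0$ with $\langle\xi,A\xi\rangle\geqslant c_0|\xi|^2$ and $|A|\leqslant C_0$ on $\mathcal A$. Take $\Lambda=\diag(\epsilon,\epsilon^2,\dots,\epsilon^n)$. Suppose that $r/2\leqslant|\xi''|/|\xi'|\leqslant R$, and put $\nu=\Lambda\xi$. Then $|\nu''|\leqslant\epsilon R|\nu'|$. Along $\dot\xi=\Lambda A\Lambda\xi$, the derivative of $\log(|\xi''|/|\xi'|)$ is
\[
\frac{\langle\nu'',A\nu\rangle}{|\xi''|^2}-\frac{\langle\nu',A\nu\rangle}{|\xi'|^2}
\leqslant\frac{|\nu'|^2}{|\xi'|^2}\Big(\frac{4C_0\epsilon R(1+\epsilon R)}{r^2}+C_0\epsilon R-c_0\Big).
\]
This is negative for small $\epsilon$. The derivative of $\log|\xi|$ is positive for every $\xi\ne0$. By compactness, both inequalities hold uniformly near $\Lambda\mathcal A\Lambda$. Finally, for small $s$, vectors with $|\xi''|/|\xi'|<r/2$ stay in $\CC_k(3r/4)$.
\end{proof}

Fix a closed Riemann surface $X$ of genus at least $n$, a square root $\KK_X^{1/2}$, and a point $o\in X$. Give $S=X\smallsetminus\{o\}$ its complete hyperbolic metric. The cusp is $\{z=x+iy:y>1\}/\Z$. Extend $y$ by $1$ to the rest of $S$, so that $\log y$ is $1$-Lipschitz.

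Given $y_0>3$ and $L>0$, put $Y=\{y\leqslant y_0\}$. A \emph{piece} is a geodesic segment in $Y$, of length in $(0,2L]$, which either has length at least $L$ or has both ends on $\partial Y$. Every complete geodesic can be cut into pieces and excursions outside $Y$. The goal of this section is the following result.

\begin{proposition}\label{prop:seed}
Let $0<r<R$ and $0<\varepsilon_0\leqslant\varepsilon_*$. There are $y_0,L,\delta$ and a trace-free $C^1$ form $\eta$ on $S$, vanishing outside $Y$, such that $\sup|\eta|\leqslant\varepsilon_0$, the connection $D_S=\nabla^0+\eta$ is flat, and:
\begin{enumerate}
\item[(a)] $N(\sigma)$ is $2\delta$-good for every piece $\sigma$;
\item[(b)] $N(\sigma)\CC_k(R)\subset\CC_k(2R)$ for all $k$ and every geodesic segment $\sigma$ of length at most $2L$;
\item[(c)] no nonzero element of $\mathfrak{sl}_{2n+1}\R$ has a bounded orbit under the holonomy of $D_S$.
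\end{enumerate}
\end{proposition}

\subsection{The second variation}

By Riemann--Roch we can choose $q_1,\dots,q_n\in H^0(X,\KK_X^{3/2})$ that are orthonormal for the Hermitian $L^2$ product of $S$. Their pointwise norms decay exponentially in $y$. A $3/2$-differential $q'$ is an $\Sp$-valued $1$-form $f_{q'}$, given in a unitary frame by $f_{q'}(v)=q'v$. Holomorphicity gives $\dd^\nabla f_{q'}=0$, and $\mathsf c\wedge f_{q'}=0$ by the formula for $\mathsf c$.

Let $q$ and $f$ be the columns $(q_j)$ and $(f_{q_j})$, and put
\[
\eta_1=-\begin{pmatrix}0&f\\ f^{\mathsf T}&0\end{pmatrix}.
\]
Then $\dd^0\eta_1=0$. The identity $a\langle ib,s\rangle-ia\langle b,s\rangle=-ia\bar b\,s$ shows that
\[
\eta_1\wedge\eta_1=\big(-i\otimes\operatorname{Re}(qq^*)+1\otimes\operatorname{Im}(qq^*)\big)\vol
\]
on $\Sp\otimes\R^n$. The block of $\eta_1\wedge\eta_1$ on $\R$ is zero. For a symmetric matrix $u$ of functions and a skew matrix $\beta$ of $1$-forms, put
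\[
\eta_2=-\tfrac12\mathsf c\otimes u-\tfrac i2\otimes*\dd u+1\otimes\beta ,
\]
extended by zero on $\R$. By \eqref{eq:cliff}, the terms containing $\mathsf c$ cancel in $\dd^0\eta_2$, and
\[
\dd^0\eta_2=i\otimes(u-\tfrac12\Delta u)\vol+1\otimes\dd\beta .
\]
So $\nabla^0+t\eta_1+t^2\eta_2$ is flat modulo $t^3$ provided that
\begin{equation}\label{eq:ubeta}
(2-\Delta)u=2\operatorname{Re}(qq^*),\qquad\dd\beta=-\operatorname{Im}(qq^*)\vol .
\end{equation}

Let $u$ be the bounded solution of the first equation. For a nonzero $\xi\in\R^n$ we have $(2-\Delta)\langle\xi,u\xi\rangle=2|\sum\xi_jq_j|^2$. The Green kernel of $2-\Delta$ is positive, so $u$ is positive definite everywhere. Comparison with the supersolution $y^{-1}-y^{-2}$ gives $u=O(1/y)$, and interior estimates give $\dd u=O(1/y)$.

The right side of the second equation has integral zero, by orthonormality. Integrate it in $y$ in the cusp. What remains is compactly supported with integral zero, so we obtain a solution $\beta=O(1/y)$.

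Along a geodesic, let $f_+\in\R^n$ be the $\Sp_+$-component of $f$, and let $\zeta$ be the bounded solution of $\dot\zeta=-\frac12\zeta+f_+$. Both change sign with the choice of a unit vector of $\Sp_+$, which does not affect what follows. Formula \eqref{eq:Q} gives $Q=\frac12u-\beta+f_+\zeta^{\mathsf T}$. Hence
\begin{equation}\label{eq:Qtilde}
Q=\widetilde Q+\frac12\frac{\dd}{\dd s}(\zeta\zeta^{\mathsf T}),\qquad
\widetilde Q=\tfrac12(u+\zeta\zeta^{\mathsf T})-\beta+\tfrac12(f_+\zeta^{\mathsf T}-\zeta f_+^{\mathsf T}).
\end{equation}
The symmetric part of $\widetilde Q$ is at least $u/2$. For $n=1$, this is the positivity found in \cite{YZ}. Moreover
\[
|\zeta|\leqslant C\int_0^\infty e^{-s/2}\min(1,e^s/y)\,\dd s=O(y^{-1/2}),
\]
so $\widetilde Q=O(1/y)$.

Let $\tau(\sigma)$ be the time that a geodesic segment $\sigma$ spends in $\{y\leqslant2\}$. The integral of $1/y$ over an excursion into $\{y>2\}$ is uniformly bounded. Two excursions are separated by a time at least $2\log2>1$. Therefore the matrices
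\begin{equation}\label{eq:averages}
\frac1{\tau(\sigma)}\int_\sigma\widetilde Q,\qquad\tau(\sigma)\geqslant1,
\end{equation}
lie in a compact set $\mathcal A$ of matrices with positive definite symmetric part.

Take $\Lambda$ and $\mathcal N$ from Lemma~\ref{lem:cones}. From now on we replace $(q,u,\beta)$ by $(\Lambda q,\Lambda u\Lambda,\Lambda\beta\Lambda)$. The equations \eqref{eq:ubeta} still hold, and the matrices \eqref{eq:averages} now lie in $\Lambda\mathcal A\Lambda$.

\subsection{Removing the deformation from the cusp}

\begin{lemma}\label{lem:cusp}
Let $\alpha$ be a smooth $\dd^0$-closed $1$-form on the cusp, with values in the odd or the even trace-free endomorphisms of $V$. If $\alpha=O(1/y)$, then $\alpha=\dd^0\psi$ for a section $\psi$ of the same bundle that tends to $0$ as $y\to\infty$.
\end{lemma}

\begin{proof}
Use the frame $e_1=y\partial_x$, $e_2=y\partial_y$. In the corresponding spin frame, sections have period $2$ in $x$. We have $\nabla^0_{e_1}=y\partial_x+E$ and $\nabla^0_{e_2}=y\partial_y+H$ for constant operators $E,H$. Here $E$ is nilpotent, $[H,E]=E$, and $H$ is diagonalizable with eigenvalues in $[-1,1]$. With $a=\alpha(e_1)$ and $b=\alpha(e_2)$, closedness reads
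\[
(y\partial_y+H-1)a=(y\partial_x+E)b .
\]
We treat the mean over $x$ and the part of mean zero separately.

On functions of mean zero, $y\partial_x+E$ has an inverse of norm $O(1/y)$, given by a finite Neumann series. Put $\psi=(y\partial_x+E)^{-1}a$. The closed form $\alpha-\dd^0\psi$ has no $e_1$-component. Its $e_2$-component is thus killed by $y\partial_x+E$, and vanishes.

For the mean, solve $(y\partial_y+H)\psi=b$ on each eigenspace $H=h$ by $\psi=y^{-h}\int^ys^{h-1}b(s)\,\dd s$. Integrate from $\infty$ if $h\leqslant0$, and from $2$ if $h>0$. Then $\psi\to0$. The function $a-E\psi$ is killed by $y\partial_y+H-1$, so it is $y^{1-H}$ applied to a constant. It tends to $0$ and $H\leqslant1$, so it is zero.
\end{proof}

Apply the lemma to $\eta_1$, and then to the resulting second order term, cutting off the primitives. We obtain a gauge transformation $\exp(t\psi_1)\exp(t^2\psi_2)$, with $\psi_1$ odd, $\psi_2$ even and $\psi_i\to0$ in the cusp. It turns $\nabla^0+t\eta_1+t^2\eta_2$ into $\nabla^0+t\eta_1^c+t^2\eta_2^c+O(t^3)$, where $\eta_1^c$ is odd, $\eta_2^c$ is even, and both have compact support.

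The two reduced cocycles are conjugate by
\[
1+t^2\big((\tfrac12\psi_1^2+\psi_2)_{++}+(\psi_1)_{+0}\,\Xi_1^c\big)+O(t^3).
\]
The coefficient of $t^2$ is bounded and tends to $0$ in the cusp. Combining this with \eqref{eq:Qtilde}, the new second variation $Q^c$ satisfies
\begin{equation}\label{eq:Qc}
\int_\sigma Q^c=\int_\sigma\widetilde Q+\Psi(\sigma_{\rm end})-\Psi(\sigma_{\rm start})
\end{equation}
for a bounded matrix function $\Psi$ on $T^1S$ that tends to $0$ in the cusp.

\subsection{Proof of Proposition~\ref{prop:seed}}

\emph{Choice of $Y$ and $L$.} Take $y_0$ so large that $\Psi$ is very small over $\partial Y$ and that $Y$ contains the supports of $\eta_1^c$ and $\eta_2^c$. We also ask that $Y$ contain the supports of the compactly supported representatives of the closed forms $f_{iq_j}^{\mathsf T}$ given by Lemma~\ref{lem:cusp}.

A piece with both ends on $\partial Y$ has $\tau\geqslant1$. With $y_0$ fixed, $\tau$ is arbitrarily large on segments in $Y$ of length at least $L$, once $L$ is large. By \eqref{eq:Qc}, we can therefore arrange that every piece has $\tau\geqslant1$ and that the matrices $\tau(\sigma)^{-1}\int_\sigma Q^c$, for pieces $\sigma$, lie in a compact subset of the interior of $\mathcal N$.

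\emph{An exactly flat connection.} We use the spaces $\Omega^p_Y$ of Appendix~\ref{app}. We look for
\[
\eta=t\eta_1^c+t^2(\eta_2^c+a)+t^3b ,
\]
with $a$ odd and $b$ even and trace-free, in the Banach space of forms in $\Omega^1_Y$ whose $\dd^0$ lies in $\Omega^2_Y$. Divide the odd part of the curvature by $t^2$ and the even part by $t^3$. This gives a polynomial map of $(t,a,b)$ into $\Omega^2_Y$, which at $t=0$ is the linear map
\[
\mathcal D(a,b)=\big(\dd^0a,\ \dd^0b+[\eta_1^c\wedge a]\big).
\]

We claim that $\mathcal D$ is onto. The odd bundle has no parallel sections, so the first component is onto by Lemma~\ref{lem:linear}(1). The parallel even sections have the form $Z=\diag(1\otimes Z',z)$, with $Z'\in\mathfrak{gl}_n\R$ and $z\in\R$. By the same lemma, it suffices to find, for each nonzero trace-free $Z$, a closed odd $a\in\Omega^1_Y$ with
\[
\int\tr([Z,\eta_1^c]\wedge a)\ne0 .
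\]
Since $Z$ is not scalar, some entry of $(Z'-z)f$ is $f_{q'}$ for a nonzero real combination $q'$ of the $q_j$. Let $a$ have a single nonzero entry, in the transposed position, equal to the compactly supported representative of $f_{iq'}^{\mathsf T}$. By Stokes' theorem the integral is $\pm2\int|q'|^2\vol\neq0$. This proves the claim.

Lemma~\ref{lem:linear}(1) also shows that $\mathcal D$ has a bounded right inverse. By the implicit function theorem, there are flat solutions with $(a,b)=O(t)$. For these, $\eta=t\eta_1^c+t^2\eta_2^c+O(t^3)$.

\emph{Properties (a) and (b).} On segments of length at most $2L$ we have $N(\sigma)=1+t^2\int_\sigma Q^c+O(t^3)$. For a piece, this is $1+t^2\tau(\sigma)A$ with $A\in\mathcal N$, if $t$ is small. Fixing a small $t>0$ gives (a), (b) and $\sup|\eta|\leqslant\varepsilon_0$.

\emph{Property (c).} The cone criterion applies along each closed geodesic of $S$, in both directions. So its holonomy has $2n+1$ eigenvalues of distinct moduli. A matrix with bounded orbit commutes with every such holonomy. Hyperbolic elements generate $\pi_1(S)$, so this matrix defines a $D_S$-parallel trace-free section.

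For small $t$, the differential in $(a,b)$ of our polynomial map is still onto. Up to scaling, it is the exterior derivative of $D_S$. By Stokes' theorem the parallel section pairs to zero with all of $\Omega^2_Y$, so it vanishes. \qed

\section{Proof of Theorem~\ref{thm:main}}

\subsection{Two linked loops of flags}

Let $n\geqslant8$ and write $\R^n=\mathbb H\oplus\mathbb H\oplus\R^{n-8}$, where $\mathbb H$ denotes the quaternions. Let the group $S^3$ of unit quaternions act by left multiplication on the second summand. For an orthonormal basis $h_1,\dots,h_4$ of $\mathbb H$, put $v_l=(h_l,h_l)$ and $v_{9-l}=(h_l,-h_l)$. Let $v_9,\dots,v_n$ be an orthonormal basis of $\R^{n-8}$. Let $F^+$ and $F^-$ be the flags of the ordered bases
\[
(v_1,\dots,v_n)\qquad\text{and}\qquad(v_n,\dots,v_9,v_1,\dots,v_8).
\]
The next lemma is the quaternionic case of the construction in \cite{ER}.

\begin{lemma}\label{lem:ER}
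If $p\neq p'$ in $S^3$, then $pF^+$ is transverse to $p'F^-$.
\end{lemma}

\begin{proof}
We may assume that $p'=1$ and $n=8$, so that $F^+=F^-=(F_k)$. For the difference of the Euclidean products on the two copies of $\mathbb H$, the orthogonal of $F_k$ is $F_{8-k}$. For $k\leqslant4$, the pairing between $pF_k$ and $F_k$ has matrix $(\langle(1-p)h_l,h_m\rangle)_{l,m\leqslant k}$. Its symmetric part is $(1-\operatorname{Re}p)$ times the identity, so it is invertible. For $k>4$, apply this to $p^{-1}$ and $8-k$.
\end{proof}

Let $E^+$ and $E^-$ be the standard flag of $\R^n$ and its opposite. The space of pairs $p\ne p'$ is simply connected. So we can choose, smoothly in $(p,p')$, an element of $\SL_n\R$ taking $(E^+,E^-)$ to $(pF^+,p'F^-)$. We restrict this choice to two Hopf circles. For $\varphi\in\mathbb T=(\R/\Z)^2$, put
\[
p(\varphi)=e^{2\pi i\varphi_1},\qquad p'(\varphi)=e^{2\pi i\varphi_2}\mathbf j ,
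\]
and let $G(\varphi)\in\SL_n\R$ be the corresponding element.

The two circles are disjoint. Hence $G(\varphi')^{-1}G(\varphi)E^+$ is transverse to $E^-$ for \emph{all} $\varphi,\varphi'$. By compactness there are $0<r<R$ with
\begin{equation}\label{eq:jump}
G(\varphi')^{-1}G(\varphi)\,\CC_k(r)\subset\CC_k(R)\qquad\text{for all }\varphi,\varphi',k .
\end{equation}
Choose $\varepsilon_0$ so small that conjugation by any $G(\varphi)$ or $G(\varphi')^{-1}G(\varphi)$ takes endomorphisms of $V$ of norm at most $2\varepsilon_0$ to endomorphisms of norm at most $\varepsilon_*$. Apply Proposition~\ref{prop:seed} to $r,R,\varepsilon_0$. Then fix an integer $T$ with
\begin{equation}\label{eq:T}
(1-\delta)^{T-1}R\leqslant r,\qquad(1+\delta)^{T/2}\geqslant\max_{\varphi,\varphi'}|G(\varphi')^{-1}G(\varphi)| .
\end{equation}

\subsection{Closing the cusps}

Let $\Sigma\to X$ be a connected finite cover, branched only over $o$, with all local degrees odd. Then the pulled back spin structure extends to $\Sigma$. Let $\widehat Y$ be the preimage of $Y$. The components of $\Sigma\smallsetminus\widehat Y$ are open discs, which we call \emph{faces}. The \emph{width} of a face is the local degree at its centre.

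On a face of width $w$, use the metric
\[
\frac{2\pi/w}{\sinh(2\pi y/w)}\,|\dd z| ,
\]
which is the Poincar\'e metric in the coordinate $e^{2\pi iz/w}$. Join it conformally to the metric of $S$ on the collar $y_0-1\leqslant y\leqslant y_0$, using a fixed cutoff function of $y$. As $w\to\infty$, the result converges smoothly to the metric of $S$ wherever $y$ is bounded. So, if all widths are large, $\Sigma$ is negatively curved and the circles $y=\mathrm{const}\geqslant2$ bound convex discs. The faces are round hyperbolic discs. We identify the spinor bundles of conformal metrics by rescaling, and we define pieces in $\widehat Y$ as in $Y$.

\begin{proposition}\label{prop:glue}
There are $w_0,\varepsilon>0$ with the following property. Let $\Sigma$ be as above, of genus $g$, with all widths at least $w_0$. Suppose that its faces are divided into \emph{ordinary} and \emph{special} ones, and that $\varphi\colon\widehat Y\to\mathbb T$ is smooth. Assume that:
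\begin{enumerate}
\item[(i)] a geodesic spends time at least $2LT$ in $\widehat Y$ between any two passages through special faces;
\item[(ii)] $\|\dd\varphi\|_{C^2}\leqslant\varepsilon$, and $\varphi$ is constant on the boundary of each ordinary face.
\end{enumerate}
For each special face $B$, let $(b_B,b'_B)\in\Z^2$ be the degree of $\varphi$ on $\partial B$. Then there is a Borel Anosov representation $\rho\colon\pi_1(\Sigma)\to\SL_{2n+1}\R$ with
\[
P(\rho)=n(g-1)\pm8\sum_Bb_Bb'_B ,
\]
where the sign is universal.
\end{proposition}

\begin{proof}
Extend $\varphi$ by constants over the ordinary faces, and write $G$ for $G\circ\varphi$.

\emph{Step 1: a flat connection.} Let $\nabla^0_\Sigma$ be the model connection of the metric of $\Sigma$. The connection $\nabla^0_\Sigma+G\eta G^{-1}$ is defined on all of $\Sigma$, because $\eta$ vanishes outside $\widehat Y$. It is flat on the faces. On $\widehat Y$, the gauge transformation $G$ turns it into
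\[
D_S+b_0,\qquad b_0=G^{-1}\dd G+(\nabla^0_\Sigma-\nabla^0).
\]
The form $b_0$ is $C^2$-small when $w_0^{-1}$ and $\varepsilon$ are small. The curvature is the sum of the curvature of $\nabla^0_\Sigma$ and of $[b_0\wedge\eta]$. It is therefore a small element of $\Omega^2_{\widehat Y}$.

By Proposition~\ref{prop:seed}(c) and Proposition~\ref{prop:correct}, there is a trace-free $b\in\Omega^1_{\widehat Y}$ such that
\[
D=\nabla^0_\Sigma+G(\eta+b)G^{-1}
\]
is flat on $\Sigma$. Moreover $\|b\|_{C^1}\to0$ as $w_0^{-1},\varepsilon\to0$, uniformly in $\Sigma$ and $\varphi$. Let $\rho$ be the holonomy of $D$. Section~\ref{sec:reduced} applies to $D$, and its reduced cocycle $N$ is trivial on the faces.

\emph{Step 2: pieces.} For a segment $\sigma$ from $z$ to $z'$, both outside the special faces, put
\[
\widetilde N(\sigma)=G(z')^{-1}N(\sigma)G(z).
\]
We claim that, for small $w_0^{-1}$ and $\varepsilon$, the matrix $\widetilde N(\sigma)$ is $\delta$-good for every piece, and maps $\CC_k(R)$ into $\CC_k(3R)$ for every subsegment of a piece.

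Otherwise, take a sequence of counterexamples $\sigma_l$, starting at points $z_l$, with $w_0^{-1},\varepsilon\to0$. Extend them to complete geodesics and project to $X$. Along a subsequence, the projections converge on bounded time intervals to a geodesic of $S$. The $\sigma_l$ converge to a segment $\sigma$, which is a piece if the $\sigma_l$ are.

In a bounded time interval, the points of the geodesic that lie in $\widehat Y$ are joined to $z_l$ by paths in $\widehat Y$ of bounded length. So $G(z_l)^{-1}G\to1$ at these points. After conjugation by the constant $G(z_l)$, the perturbation $G(\eta+b)G^{-1}$ thus converges to $\eta$ along the geodesic, and stays bounded by $\varepsilon_*$. By the continuity of $\Xi$ and by \eqref{eq:N}, $\widetilde N(\sigma_l)$ converges to the reduced cocycle of $D_S$ along $\sigma$. This contradicts Proposition~\ref{prop:seed}(a) or (b).

\emph{Step 3: domination.} Cut a complete geodesic into pieces and passages through faces. An ordinary passage has $\widetilde N=1$. A special passage has $\widetilde N=G(z')^{-1}G(z)$. By (i), at least $T$ pieces follow it before the next special passage.

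Group each special passage with the next $T$ pieces into a block, and let each remaining piece be a block of its own. By \eqref{eq:jump} and \eqref{eq:T}, every block maps $\CC_k(r)$ into $\CC_k((1-\delta)r)$ for all $k$. The blocks and the ordinary passages have bounded duration, and the block matrices stay in a compact set. By the cone criterion, $N$ has a dominated splitting $\mathcal L$ of $U\times\R^n$ into lines.

This splits $W_+$. Since $W_-(v)=W_+(-v)$, it also splits $W_-$. Hence $\rho$ is Borel Anosov.

Let $F\colon U\to\Fl(\R^n)$ be the flag field of $\mathcal L$. Let $\mathcal O(m)$ be the set of flags whose $k$-plane lies in $\CC_k(m)$ for every $k$. The argument above also gives:
\begin{align}
F(v)&\in G(\pi v)\,\mathcal O(3R)&&\text{if $\pi v$ is not in a special face},\label{eq:outside}\\
F(v)&\in G(\pi v)\,\mathcal O(r)&&\text{if $v$ is entering a special face}.\label{eq:entry}
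\end{align}

\emph{Step 4: reduction to $F$.} Deform $W_+,W_0,W_-$ linearly to $V_+,V_0,V_-$. The splitting of $\rho$ at $v$ becomes
\[
\big(\Sp_+\otimes\mathcal L(v)\big)\oplus\R\oplus\big(\Sp_-\otimes\mathcal L(-v)\big).
\]
Rotating the fibres of $U$ deforms $\mathcal L(-v)$ to $\mathcal L(v)$. So, up to order, the splitting is homotopic to $((\Sp_+\oplus\Sp_-)\otimes\mathcal L)\oplus\R$. By \eqref{eq:sumtensor} and \eqref{eq:sym},
\begin{equation}\label{eq:PF}
P(\rho)=n(g-1)+2P(F).
\end{equation}

Using the trivial connection for $A$, we have $P(F)=\langle\varpi,F_*[U]\rangle$ for a fixed class $\varpi\in H^3(\Fl(\R^n);\R)$. We evaluate $\varpi$ on the orbit map $\iota\colon S^3\to\Fl(\R^n)$, $p\mapsto pF^+$. There $A-B$ is left multiplication by $a=p^{-1}\dd p$ on $\mathbb H$. We have $a\wedge a\wedge a=\pm6\,\vol_{S^3}$, so $\cs=-\frac13\tr(a\wedge a\wedge a)$ has integral $\pm16\pi^2$. Hence
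\begin{equation}\label{eq:four}
\langle\varpi,\iota_*[S^3]\rangle=\pm4 .
\end{equation}

\emph{Step 5: the linking number.} Extend $p'\circ\varphi$ over the special faces to a map $\hat p\colon\Sigma\to S^3$. Put $\widetilde F(v)=\hat p(\pi v)^{-1}F(v)$. This changes $F$ by a bundle automorphism over $\Sigma$, so $P(\widetilde F)=P(F)$.

Let $\mathcal U$ be the contractible set of flags transverse to $F^-$. Since $G\,E^-=\hat p\,F^-$ outside the special faces, \eqref{eq:outside} shows that $\widetilde F$ takes values in $\mathcal U$ there. Thus, in $H_3(\Fl(\R^n))=H_3(\Fl(\R^n),\mathcal U)$, the class $\widetilde F_*[U]$ is the sum of the relative classes of the solid tori $\pi^{-1}(\overline B)$ over the special faces $B$.

For $v\in\pi^{-1}(\overline B)$, let $e(v)\in\partial B$ be the point where the geodesic of $v$ enters $\overline B$. The map $e$ is continuous. Since $N$ is trivial on $B$, the flag $F$ is constant along chords. By \eqref{eq:entry} and continuity, $F(v)\in G(e(v))\mathcal O(r)$.

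The flow $\diag(e^{-s},\dots,e^{-ns})$ contracts $\mathcal O(r)$ within itself to $E^+$. This deforms $F(v)$ to $G(e(v))E^+=p(\varphi(e(v)))F^+$. By \eqref{eq:jump}, $\widetilde F$ keeps the boundary torus inside $\mathcal U$ during the deformation. So the relative class is the image under $\iota$ of the class of
\[
\big(\pi^{-1}(\overline B),\pi^{-1}(\partial B)\big)\longrightarrow(S^3,S^3\smallsetminus\{1\}),\qquad
v\longmapsto\hat p(\pi v)^{-1}\,p(\varphi(e(v))).
\]

The map $(\pi,e)$ to $\overline B\times\partial B$ preserves boundaries and is an orientation preserving diffeomorphism over $B$. The degree of the displayed map is therefore, up to a universal sign, the intersection number of the disc $\hat p|_{\overline B}$ with the loop $p\circ\varphi|_{\partial B}$. This is the linking number of two Hopf circles traversed $b'_B$ and $b_B$ times, namely $\pm b_Bb'_B$. Now \eqref{eq:PF} and \eqref{eq:four} give the formula.
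\end{proof}

\begin{remark}\label{rem:invariants}
Every loop in $U$ can be moved off the solid tori, and $\hat p$ is null-homotopic. So $F$ is trivial on $\pi_1(U)$. By Step 4, the line bundles $L_i$ and the free homotopy class of the limit curve do not depend on $\varphi$.
\end{remark}

\subsection{Tensor products}

The next step follows the use of tensor products in \cite{YZ}.

\begin{lemma}\label{lem:tensor}
If $w_0$ is large enough in Proposition~\ref{prop:glue}, there is a Fuchsian $j\colon\pi_1(\Sigma)\to\SL_2\R$ such that $\rho\otimes\Sym^{k-1}j$ is Borel Anosov for every $k\geqslant1$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:correct} to the flat bundle $\Sp$ over $S$. This gives a flat connection $\nabla^0_\Sigma+b$ on $\Sp$ over $\Sigma$, where $b$ vanishes outside $\widehat Y$ and is as small as we wish. Its holonomy $j$ is Anosov, hence Fuchsian.

Let $\gamma$ be a closed geodesic of length $\ell$ that spends time $\ell_Y$ in $\widehat Y$. The faces have bounded diameter, so $\ell_Y/\ell$ is bounded below independently of $\gamma$. Put $\lambda=\log|\lambda_1(j(\gamma))|$ and $\mu_i=\log|\lambda_i(\rho(\gamma))|$. By \eqref{eq:N} with $n=1$, we have $\lambda=\ell/2+O(\ell_Y\sup|b|)$.

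Each piece has length at most $2L$ and expands all vectors by at least $1+\delta$. By \eqref{eq:T}, the special passages cancel at most half of this growth. Applying this to high powers of $\gamma^{\pm1}$ gives
\[
\mu_n,\ -\mu_{n+2}\ \geqslant\ \frac\ell2+\frac{\log(1+\delta)}{4L}\,\ell_Y .
\]
So, for small $b$, there is $c>0$ independent of $\gamma$ with $\mu_n-\mu_{n+2}-2\lambda\geqslant c\ell$. We may also assume that $\mu_i-\mu_{i+1}\geqslant c\ell$ for all $i$.

By Section~\ref{sec:reduced}, $|2\lambda-\ell|\leqslant\ell/10$, and each $\mu_i$ is within $\ell/20$ of $\ell/2$, $0$ or $-\ell/2$. For $i<i'$, the difference $\mu_i-\mu_{i'}$ therefore lies in one of the intervals
\[
[c\ell,\ \ell/10],\qquad[2\ell/5,\ 3\ell/5],\qquad[2\lambda+c\ell,\ 2\lambda+\ell/5].
\]
In each case its distance to $2\lambda\Z$ is at least a fixed positive multiple of $\ell$. The logarithmic eigenvalue moduli of the tensor product are $\mu_i+(k+1-2l)\lambda$ for $1\leqslant l\leqslant k$. So Definition~\ref{def:anosov} is satisfied. The same intervals show that the order of these numbers depends only on $n$ and $k$.
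\end{proof}

\subsection{Choice of the surfaces}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix an odd $w\geqslant w_0$, and give $o$ the structure of a cone point of order $w$. The orbifold group is residually finite. So there are covers $\Sigma_1\to X$ with all widths equal to $w$ and with arbitrarily large injectivity radius. Choose one, of genus $g_1$, with three faces $B_1,B_2,B_3$ that are very far apart.

Let $\Sigma\to\Sigma_1$ be any connected finite cover that is branched only over the centres of these faces, with odd local degrees. Declare the faces over $B_1,B_2,B_3$ to be special. We check condition (i) of Proposition~\ref{prop:glue}. Outside the special faces and their collars, the covering is a local isometry. By convexity, a geodesic between two special passages contains a segment in this region that joins two collars. Its projection to $\Sigma_1$ joins distinct lifts of the enlarged discs $B_i$ in the universal cover, so it is as long as we wish. The faces of $\Sigma_1$ have bounded diameter and are uniformly separated. So (i) holds for all such $\Sigma$, once $\Sigma_1$ and the $B_i$ are suitably chosen. We fix them from now on.

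\emph{Covers of arbitrary large genus.} Let $M\geqslant2g_1$ and $0\leqslant l\leqslant g_1-2$. A cycle of length $2l+1$ is conjugate to its square, so it is a commutator in the symmetric group on $M$ letters. Use one handle of $\Sigma_1$ to realize this commutator, and an $M$-cycle on another handle to get transitivity. This gives a connected cover $\Sigma'\to\Sigma_1$ of degree $M$, unbranched except at one point of local degree $2l+1$ over the centre of $B_3$. Its genus is $1+M(g_1-1)+l$. Every large genus arises in this way.

\emph{A region with slow winding.} Let $\mathsf D\subset\Sigma_1$ be a closed disc that contains $\overline B_1\cup\overline B_2$ in its interior and misses the closures of all other faces. On the complement of the two centres in $\mathsf D$, fix a smooth map $\theta_0$ to $\R/\Z$. We take it to vanish near $\partial\mathsf D$ and to have degree $1$ on $\partial B_1$ and $-1$ on $\partial B_2$.

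For odd $a$, the equation $a\theta=\theta_0$ in $\R/\Z$ defines a cyclic cover of $\mathsf D$ of degree $a$, totally branched over the two centres. It has $a$ boundary circles, and $\theta=0$ on one of them. Cap the others with copies of $\Sigma_1\smallsetminus\mathsf D$, and extend $\theta$ by constants. We obtain a surface $H_a$ of genus $(a-1)g_1$ with one boundary circle. The map $\theta$ has degrees $1$ and $-1$ around the two branched faces and is constant on all other faces. Outside the faces, $\|\dd\theta\|_{C^2}\leqslant C_1/a$, with $C_1$ independent of $a$.

\emph{Conclusion.} Given a large $g$, let $a$ be the largest odd integer with $2(a-1)g_1\leqslant g/2$. Choose $\Sigma'$ of genus $g-2(a-1)g_1$, and replace two lifts of $\mathsf D$ by copies of $H_a$. The result $\Sigma$ has genus $g$, and it is a cover of $\Sigma_1$ of the kind considered above.

Put $\varphi=(b_i\theta,b_i'\theta)$ on the $i$-th copy of $H_a$, and $\varphi=0$ elsewhere. Condition (ii) holds if the four integers $b_i,b_i'$ have absolute value at most $b_*=\lfloor\varepsilon a/(2C_1)\rfloor$. The nonzero degrees on special faces are $\pm(b_i,b_i')$. So Proposition~\ref{prop:glue} gives a Borel Anosov $\rho$ with
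\[
P(\rho)=n(g-1)\pm16(b_1b_1'+b_2b_2').
\]
With $b_1=b_*$ and $b_2=1$, we obtain $P(\rho)=n(g-1)+16m$ for any integer $m$ with $|m|\leqslant b_*^2$. Moreover $b_*^2\geqslant cg^2$ for large $g$.

Finally, let $\rho_m=\rho\otimes\Sym^{k-1}j$, with $j$ from Lemma~\ref{lem:tensor}. By \eqref{eq:sumtensor} and \eqref{eq:sym},
\[
P(\rho_m)=kP(\rho)+(2n+1)\frac{k^3-k}6(g-1)=I(g-1)+16km .
\]
The surface $\Sigma$ and the representation $j$ do not depend on $m$. So the last assertion of the theorem follows from Remark~\ref{rem:invariants}.
\end{proof}

\section{Applications}

\subsection{Virtual deformation classes}

\begin{proof}[Proof of Corollary~\ref{cor:virtual}]
Let $s\in\mathbb Q$. There are arbitrarily large $g$ for which $m=(s-I)(g-1)/(16k)$ is an integer. For large such $g$ we have $|m|\leqslant cg^2$, and then $P(\rho_m)/(g-1)=s$. Different values of $s$ give different classes. By Section~\ref{sec:model}, all the representations excluded in the statement have $P/(g-1)$ equal to a positive integer.
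\end{proof}

\subsection{Components in a fixed genus}

\begin{proof}[Proof of Corollary~\ref{cor:components}]
The function $P$ is locally constant and invariant under mapping classes. It takes distinct values on the $\rho_m$ with $|m|\leqslant cg^2$.
\end{proof}

\subsection{Hyperbolic \texorpdfstring{$3$}{3}-manifolds}

\begin{proof}[Proof of Proposition~\ref{prop:3mfd}]
Let $\pi_1(\Sigma)$ be a quasi-Fuchsian subgroup, and let $E\to\Sigma$ be the flat bundle of the restricted representation. After passing to a double cover, we may assume that $\pi_1(\Sigma)$ preserves a closed disc $\mathsf D\subset\partial\mathbf H^3$ bounded by its limit circle. Then $U=\pi_1(\Sigma)\backslash(\widetilde\Sigma\times\partial\mathsf D)$ bounds the compact oriented $4$-manifold $\pi_1(\Sigma)\backslash(\widetilde\Sigma\times\mathsf D)$. The limit map of the $3$-manifold group extends the flag field $F$ continuously over it. So $F_*[U]=0$ in $H_3(\Fl(E))$, and $P=0$.
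\end{proof}

\appendix

\section{Flat connections on finite covers}\label{app}

Let $W$ be a flat bundle over $S$ with a $C^1$ connection form. For a finite cover $\widehat S\to S$, let $\widehat Y$ be the preimage of $Y$. Let $\Omega^p_{\widehat Y}$ be the Banach space of $C^1$ forms of degree $p$ on $\widehat S$, with values in $W$, that vanish outside $\widehat Y$. We write $\|\cdot\|$ for the $C^1$ norm pulled back from $S$.

\begin{lemma}\label{lem:linear}
\begin{enumerate}
\item[(1)] A form $\alpha\in\Omega^2_Y$ equals $\dd b$ for some $b\in\Omega^1_Y$ if and only if $\int Z(\alpha)=0$ for every parallel section $Z$ of $W^*$. The form $b$ can be given by a bounded linear operator.
\item[(2)] Suppose that no nonzero vector of $W^*$ has a bounded holonomy orbit. Then there is $C$, independent of the cover, such that every $\alpha\in\Omega^2_{\widehat Y}$ equals $\dd b$ for some $b\in\Omega^1_{\widehat Y}$ with $\|b\|\leqslant C\|\alpha\|$.
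\end{enumerate}
\end{lemma}

\begin{proof}
Let $h\,\dd x\wedge\dd y$ be a $C^1$ form supported in $[0,1]^2$, with integral zero. Put $m(y)=\int h\,\dd x$, and let $\chi(x)$ be a bump function on $(0,1)$ with integral $1$. Then
\[
\Big(\int_0^x(h-\chi m)\Big)\dd y-\chi(x)\Big(\int_0^ym\Big)\dd x
\]
is a primitive supported in the square, with $C^1$ norm $O(\|h\|)$.

Choose finitely many closed coordinate squares in $Y$ whose relative interiors cover $Y$. Fix a subordinate partition of unity and, on each square, a flat trivialization and a bump $2$-form of integral $1$. Let $\mathcal G$ be a finite connected graph with a vertex for each square, whose edges are given by components of overlaps. We take enough edges for $\pi_1(\mathcal G)$ to surject onto $\pi_1(Y)$. Lift all of this to the cover, and call the lifted graph $\widehat{\mathcal G}$.

By the first paragraph, up to the differential of a form of norm $O(\|\alpha\|)$, the form $\alpha$ is a sum of bump forms with coefficients in $W$ of size $O(\|\alpha\|)$. A coefficient can be moved along an edge at the same cost, by passing through a bump form in the overlap. So it remains to write a $W$-valued $0$-chain on $\widehat{\mathcal G}$ as a boundary. Finite-dimensional duality now gives (1).

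For (2) we need a bound in $\ell^\infty$. By duality, it is enough to prove that
\[
\|u\|_{\ell^1}\leqslant C\|\partial^*u\|_{\ell^1}
\]
for all $W^*$-valued $0$-cochains $u$ on all the graphs $\widehat{\mathcal G}$, where $\partial^*$ is the coboundary. Suppose instead that $\|u_l\|_{\ell^1}=1$ and $\|\partial^*u_l\|_{\ell^1}\to0$, on a sequence of covers. For a vertex $v$ of $\mathcal G$, define a seminorm on the fibre $W_v$ by
\[
\nu_{l,v}(\xi)=\sum_{\hat v\text{ over }v}|u_l(\hat v)(\xi)| .
\]
These seminorms are uniformly bounded, and the sum of their values on fixed bases of the $W_v$ is bounded below. Along each edge of $\mathcal G$ they agree, under parallel transport, up to $O(\|\partial^*u_l\|_{\ell^1})$. A subsequence therefore converges to a nonzero seminorm that is invariant under the holonomy. Any nonzero linear functional bounded by this seminorm has a bounded orbit, which is a contradiction.
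\end{proof}

\begin{proposition}\label{prop:correct}
Let $D$ be a flat $C^1$ connection over $S$ with holonomy in $\SL_m\R$. Suppose that no nonzero element of $\mathfrak{sl}_m\R$ has a bounded orbit. Then there are $\varepsilon_1,C>0$, independent of the finite cover, with the following property. Let $b_0$ be a trace-free $C^1$ form on $\widehat Y$ with $\|b_0\|\leqslant\varepsilon_1$. Suppose that the curvature $F_0$ of $D+b_0$, extended by zero, lies in $\Omega^2_{\widehat Y}$ and satisfies $\|F_0\|\leqslant\varepsilon_1$. Then $D+b_0+b$ is flat on $\widehat Y$ for some trace-free $b\in\Omega^1_{\widehat Y}$ with $\|b\|\leqslant C\|F_0\|$.
\end{proposition}

\begin{proof}
The bundle of trace-free endomorphisms is self-dual, so Lemma~\ref{lem:linear}(2) applies to it, with a constant $C'$. Suppose that $D+b_l$ has curvature $F_l\in\Omega^2_{\widehat Y}$. Choose $a_l\in\Omega^1_{\widehat Y}$ with $\dd^Da_l=-F_l$ and $\|a_l\|\leqslant C'\|F_l\|$, and put $b_{l+1}=b_l+a_l$. Then
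\[
F_{l+1}=[b_l\wedge a_l]+a_l\wedge a_l\in\Omega^2_{\widehat Y}.
\]
If $\varepsilon_1$ is small, induction gives $\|F_l\|\leqslant2^{-l}\|F_0\|$ and $\|b_l\|\leqslant(1+2C')\varepsilon_1$. So $b=\sum a_l$ converges in $C^1$ and has the required properties.
\end{proof}

\end{document}
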